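\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand{\setR}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\inn}[2]{\langle #1, #2 \rangle}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}

\title{The Banach--Mazur Distance to the Cube\\ via Partial Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A question of Pe{\l}czy\'nski asks how far a symmetric convex body in $\setR^n$ can be from the cube in the \emph{Banach--Mazur distance}. We prove an upper bound of $O(n^{2/3})$, improving the $O(n^{5/6})$ bound of Giannopoulos, and we show that this is tight up to a factor of $O((\log n)^{1/6})$. The upper bound comes from a proportional Dvoretzky--Rogers factorization with constant $O(\eps^{-1/2})$, where the exponent is optimal. We obtain it by combining a hereditary determinant bound with the fractional partial colorings that Reis and Rothvoss found in sets of exponentially small Gaussian measure.
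\end{abstract}

\section{Introduction}

A classical theorem of John~\cite{John48} places every symmetric convex body in $\setR^n$ within Banach--Mazur distance $\sqrt n$ of the Euclidean ball, and this bound is attained. Hence any two such bodies are at distance at most $n$, and Gluskin~\cite{Glu81} showed that two independent random polytopes reach this order. Pe{\l}czy\'nski~\cite{Pel84} asked what happens when one of the two bodies is the cube, that is, he asked for the order of
\[
 R(n) := \max\big\{ d(K,B_\infty^n) : K \subseteq \setR^n \text{ a symmetric convex body}\big\}.
\]
By polarity one may replace the cube by the cross-polytope $B_1^n$, and we will always do so. We refer to Lassak and Szarek~\cite{LS26} for a recent survey on the Banach--Mazur distance.

The first bound of the form $R(n) = o(n)$ is due to Bourgain and Szarek~\cite{BS88}. Their tool was the \emph{proportional Dvoretzky--Rogers factorization}: for some $m \ge (1-\eps)n$, the identity $\ell_1^m \to \ell_2^m$ factors through any given $n$-dimensional normed space with a constant that depends only on $\eps$. Szarek and Talagrand~\cite{ST89} made this dependence polynomial and obtained $R(n) \le O(n^{7/8})$. Giannopoulos~\cite{Gia95,Gia96} then proved $R(n) \le O(n^{5/6})$ and a factorization constant of $O(1/\eps)$. Later Youssef~\cite{You14} recovered both bounds with better constants, using the barrier method of Batson, Spielman and Srivastava~\cite{BSS12}. These are the best upper bounds that we know of.

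On the side of lower bounds, Szarek~\cite{Sza90} showed that $R(n) \ge \Omega(\sqrt n \log n)$, so the cube behaves differently from the ball. Tikhomirov~\cite{Tik19} gave the first polynomial improvement, namely $n^{5/9}$ up to logarithmic factors.\footnote{We recall that 2026 preprints of Friedland and of Hmadi raise this exponent further for Gaussian polytopes. We have not been able to consult them, so we do not claim that the exponent $2/3$ in our \emph{lower} bound is new. Our proof does not rely on them.} Both results use random polytopes in the style of Gluskin.

In this paper we determine the exponent of $R(n)$. The upper bound is a discrepancy argument that follows the approach of Reis and Rothvoss~\cite{RR23}. They showed that a symmetric convex set of Gaussian measure $e^{-\alpha n}$ contains a fractional partial coloring, up to scaling, however large the constant $\alpha$ is and even under linear constraints. They also showed that volume information suffices for this as long as it is \emph{hereditary}, meaning that it holds on every set of coordinates. Our starting point is that every convex body carries hereditary information of this kind: in a basis of maximal determinant, all minors are at most one. We use partial colorings to turn this into a factorization (Section~\ref{sec:main}), and then complete the factorization to a cross-polytope (Section~\ref{sec:complete}). A second argument with maximal determinants gives the lower bound (Section~\ref{sec:lower}).

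\medskip
\textbf{Notation.} We write $B_p^n$ for the unit ball of $\ell_p^n$, $\bm e_1,\ldots,\bm e_n$ for the standard basis and $\gamma_n$ for the standard Gaussian measure. A symmetric convex body $K$ has norm $\|\cdot\|_K$ and polar $K^\circ$. The \emph{Banach--Mazur distance} $d(K,L)$ is the least $\lambda$ so that $\bm TL \subseteq K \subseteq \lambda \bm TL$ for some linear map $\bm T$. A \emph{Euclidean seminorm} is the square root of a positive semidefinite quadratic form. For weights $\bm w \in \setR^n_{\ge 0}$ we set $\|\bm z\|_{\bm w} := (\sum_i w_iz_i^2)^{1/2}$, and for $S \subseteq [n]$ we set $w^S := \prod_{i \in S} w_i$ and $S^c := [n]\setminus S$. By $\vol(\bm v_1,\ldots,\bm v_j)$ we mean the $j$-dimensional volume of the parallelepiped spanned by these vectors, which is $1$ if $j=0$. Logarithms are natural and $0^0 := 1$.

\subsection{Our contribution}

Our main result is the following upper bound:

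\begin{theorem}\label{thm:upper}
Every symmetric convex body $K \subseteq \setR^n$ satisfies
\[
 d(K,B_1^n) \le C n^{2/3}
\]
for some universal constant $C>0$.
\end{theorem}

It rests on a proportional Dvoretzky--Rogers factorization in which the constant $O(1/\eps)$ of~\cite{Gia96} is replaced by its square root:

\begin{theorem}\label{thm:DR}
Let $K \subseteq \setR^n$ be a symmetric convex body and $0<\eps<1$. Then there are $m \ge (1-\eps)n$ vectors $\bm x_1,\ldots,\bm x_m \in K$ and a linear map $\bm P : \setR^n \to \setR^m$ so that $\bm P\bm x_i = \bm e_i$ for all $i \in [m]$ and
\[
 \|\bm P\bm u\|_2 \le \frac{C}{\sqrt{\eps}} \cdot \|\bm u\|_K \qquad \forall \bm u \in \setR^n,
\]
for some universal constant $C>0$.
\end{theorem}

We show that Theorem~\ref{thm:upper} is tight up to a small power of the logarithm:

\begin{theorem}\label{thm:lower}
Let $N := n^2$ and let $\bm g_1,\ldots,\bm g_N \sim N(\bm 0,\bm I_n)$ be independent. With probability $1-o(1)$, the polytope $K := \conv\{\pm \bm g_1,\ldots,\pm \bm g_N\}$ satisfies
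\[
 d(K,B_1^n) \ge \frac{c\, n^{2/3}}{(\log n)^{1/6}}
\]
for some universal constant $c>0$.
\end{theorem}

Together these results determine the exponent in both problems. They leave a gap of $(\log n)^{1/6}$ for $R(n)$, which we do not close.

\begin{corollary}\label{cor:exponents}
One has $R(n) = n^{2/3+o(1)}$. Moreover, Theorem~\ref{thm:DR} becomes false if $\eps^{-1/2}$ is replaced by $\eps^{-a}$ for a constant $0 \le a<1/2$.
\end{corollary}

Finally we state the sparsification result behind Theorem~\ref{thm:DR}. We say that a symmetric convex body $K$ is in \emph{maximal determinant position} if $\bm e_1,\ldots,\bm e_n \in K$ and $|\det(\bm u_1,\ldots,\bm u_n)| \le 1$ for all $\bm u_1,\ldots,\bm u_n \in K$. By compactness, every $K$ has a linear image in this position. The theorem says that $k$ reweighted coordinates control the Euclidean norm, up to an error of $O(\sqrt{n/k})$ on $K$ that is itself Euclidean.

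\begin{theorem}\label{thm:sparsify}
Let $K \subseteq \setR^n$ be in maximal determinant position and let $0<k\le n$ be real. Then there are weights $\bm w \in \setR^n_{\ge 0}$ with at most $k$ nonzero entries and a Euclidean seminorm $q \le \|\cdot\|_K$ so that
\[
 \|\bm z\|_2 \le C \Big( \|\bm z\|_{\bm w} + \sqrt{\frac nk} \cdot q(\bm z)\Big) \qquad \forall \bm z \in \setR^n,
\]
for some universal constant $C>0$.
\end{theorem}

\section{Preliminaries}

We need two results from discrepancy theory. The first is the partial coloring theorem of Reis and Rothvoss, which we state without its shift and without its algorithmic content.

\begin{theorem}[{\cite[Theorem 6]{RR23}}]\label{thm:RR}
For all $\alpha,\beta,\gamma>0$ there is a constant $C(\alpha,\beta,\gamma)$ with the following property. If $Q \subseteq \setR^s$ is symmetric and convex with $\gamma_s(Q) \ge e^{-\alpha s}$ and $H \subseteq \setR^s$ is a subspace with $\dim(H) \ge \beta s$, then some $\bm x \in (C(\alpha,\beta,\gamma) \cdot Q) \cap H \cap [-1,1]^s$ has at least $(\beta-\gamma)s$ coordinates in $\{-1,1\}$.
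\end{theorem}

The second is a volume bound for the body of spectrally small colorings. Related Gaussian estimates appeared earlier in~\cite{RR20,JRT24}.

\begin{theorem}[{\cite[Corollary 31]{RR26}}]\label{thm:spectral}
There is a universal constant $c_0>0$ with the following property. Let $\bm A_1,\ldots,\bm A_s \in \setR^{j\times j}$ be positive semidefinite with sum $\bm B$, and let $\delta>0$ satisfy $s \ge c_0j/\delta^2$. Then
\[
 Q := \Big\{\bm x \in [-1,1]^s : -\delta \bm B \preceq \sum_{i=1}^s x_i\bm A_i \preceq \delta \bm B\Big\}
\]
has volume at least $2^{-5s}$.
\end{theorem}

The Gaussian density is at least $(2\pi e)^{-s/2}$ on the cube, so this set has $\gamma_s(Q) \ge e^{-5s}$. Thus we will need Theorem~\ref{thm:RR} for a large value of $\alpha$.

The hereditary property of the maximal determinant position is immediate:

\begin{lemma}\label{lem:minors}
Let $K$ be in maximal determinant position. Then every square submatrix of a matrix with columns in $K$ has determinant at most $1$ in absolute value. In particular $K \subseteq B_\infty^n$.
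\end{lemma}
\begin{proof}
If the submatrix uses the rows $S$ of the columns $\bm u_1,\ldots,\bm u_{|S|}$, append the columns $\bm e_i \in K$ for $i \notin S$.
\end{proof}

For Section~\ref{sec:lower} we recall that $\vol(\bm v_1,\ldots,\bm v_j)$ is the Euclidean norm of $\bm v_1 \wedge \cdots \wedge \bm v_j$. In particular its square is a positive semidefinite quadratic form in each argument. Jacobi's identity for complementary minors of a Gram matrix and Hadamard's inequality give the following, where $\bm x_S$ stands for the list $(\bm x_i)_{i \in S}$.

\begin{lemma}\label{lem:jacobi}
Let $\bm x_1,\ldots,\bm x_n$ be a basis of $\setR^n$ with dual basis $\bm f_1,\ldots,\bm f_n$. For every $S \subseteq [n]$,
\[
 \vol(\bm x_{S^c}) = \vol(\bm x_{[n]}) \cdot \vol(\bm f_S) \le \vol(\bm x_{[n]}) \cdot \prod_{i \in S}\|\bm f_i\|_2 .
\]
\end{lemma}

\section{Main technical result}\label{sec:main}

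In this section we prove Theorem~\ref{thm:sparsify}. As in~\cite{RR20}, we start from the weights $\bm w = \bm 1$ and shrink their support by repeated partial colorings. One coloring can preserve $\|\cdot\|_{\bm w}$ on a subspace of small dimension, so we need $K$ to lie close to such a subspace. Since Lemma~\ref{lem:minors} is hereditary, this holds for \emph{every} choice of weights, and we may pick a new subspace in each round. The proof is the classical greedy argument that bounds widths by determinants; see~\cite{LSV86,DNTT18} for the role of minors in hereditary discrepancy.

\begin{lemma}\label{lem:width}
Let $K \subseteq \setR^n$ be in maximal determinant position, let $\bm w \in \setR^n_{\ge0}$ with $\sum_i w_i = n$, and let $j \in [n]$. Then there is a subspace $E$ with $\dim(E) < j$ so that
\[
 \min_{\bm v \in E}\|\bm u-\bm v\|_{\bm w}^2 \le \frac{en}{j} \qquad \forall \bm u \in K.
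\]
\end{lemma}
\begin{proof}
For $l=1,\ldots,j$ choose $\bm u_l \in K$ at maximal $\|\cdot\|_{\bm w}$-distance $d_l$ from the span of $\bm u_1,\ldots,\bm u_{l-1}$. Then $d_1 \ge \cdots \ge d_j$. Let $\bm U$ be the matrix with columns $\bm u_1,\ldots,\bm u_j$ and let $\bm U_S$ consist of its rows in $S$. By the Cauchy--Binet formula and Lemma~\ref{lem:minors},
\[
 d_j^{2j} \le \prod_{l=1}^j d_l^2 = \det\big(\bm U^\top \mathrm{diag}(\bm w)\,\bm U\big) = \sum_{|S|=j} w^S \det(\bm U_S)^2 \le \frac{n^j}{j!} \le \Big(\frac{en}{j}\Big)^j.
\]
So we may take $E := \mathrm{span}\{\bm u_1,\ldots,\bm u_{j-1}\}$.
\end{proof}

Next we describe one round. It is important that the total weight stays fixed and that no weight more than doubles.

\begin{lemma}\label{lem:round}
There is a universal constant $C_1 \ge 1$ with the following property. Let $\bm w \in \setR^n_{\ge 0}$ have $s \ge 4$ nonzero entries, let $j \ge 1$ be an integer and let $E \subseteq \setR^n$ be a subspace with $\dim(E) \le j$. Then there is a vector $\bm w'$ with $\bm 0 \le \bm w' \le 2\bm w$, with $\sum_i w_i' = \sum_i w_i$ and with at most $\frac34 s$ nonzero entries so that
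\[
 \|\bm v\|_{\bm w'}^2 \ge \Big(1-C_1\sqrt{\frac js}\Big) \|\bm v\|_{\bm w}^2 \qquad \forall \bm v \in E.
\]
\end{lemma}
\begin{proof}
Say that $\bm w$ is supported on $[s]$. Let $\bm M \in \setR^{n\times j}$ have column span $E$ and rows $\bm M_1,\ldots,\bm M_n \in \setR^j$. Set $\bm A_i := w_i\bm M_i\bm M_i^\top$, so that $\bm y^\top \bm A_i\bm y = w_iv_i^2$ whenever $\bm v = \bm M\bm y$. Let $Q$ be the set in Theorem~\ref{thm:spectral} for $\delta := \sqrt{c_0j/s}$, and let $H := \{\bm x \in \setR^s : \sum_i w_ix_i=0\}$. Then $\gamma_s(Q) \ge e^{-5s}$ and $\dim(H) \ge \frac34 s$. With $C_0 := C(5,\frac34,\frac14)$, Theorem~\ref{thm:RR} gives a point $\bm x \in C_0Q \cap H \cap [-1,1]^s$ with at least $s/2$ coordinates in $\{-1,1\}$. After possibly replacing $\bm x$ by $-\bm x$, at least $s/4$ coordinates equal $-1$.

Set $w_i' := (1+x_i)w_i$ for $i \le s$ and $w_i':=0$ otherwise. The total weight is unchanged because $\bm x \in H$. Because $\bm x \in C_0Q$, every $\bm v \in E$ satisfies $|\sum_i x_iw_iv_i^2| \le C_0\delta\|\bm v\|_{\bm w}^2$. The claim follows with $C_1 := \max\{1,C_0\sqrt{c_0}\}$.
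\end{proof}

When $s$ coordinates are left, we will apply both lemmas with $j \approx \sqrt{ks}$. The multiplicative error is then $O((k/s)^{1/4})$ and the additive error is $O(\sqrt{n/k}\cdot (k/s)^{1/4})$. Both form geometric series, which is why no logarithm appears.

\begin{proof}[Proof of Theorem~\ref{thm:sparsify}]
Let $c_1 := 1/(8C_1^2)$. If $k < 1/c_1$ we take $\bm w := \bm 0$ and $q(\bm z) := \|\bm z\|_2/\sqrt n$, which is at most $\|\bm z\|_\infty \le \|\bm z\|_K$. So assume that $k \ge 1/c_1 \ge 8$.

We start with $\bm w^{(0)} := \bm 1$ and denote the support size of $\bm w^{(t)}$ by $s_t$. As long as $s_t>k$, we set
\[
 \eta_t := \Big(\frac{k}{s_t}\Big)^{1/4} \le 1 \qquad\text{and}\qquad j_t := \big\lceil c_1\sqrt{ks_t}\,\big\rceil .
\]
Since $c_1\sqrt{ks_t} \ge 1$ we have $j_t \le 2c_1\eta_t^2s_t \le n$, and so $C_1\sqrt{j_t/s_t} \le \eta_t/2$. Let $E_t$ be the subspace that Lemma~\ref{lem:width} gives for $\bm w^{(t)}$ and $j_t$, and let $\bm w^{(t+1)}$ be the weights that Lemma~\ref{lem:round} gives for $\bm w^{(t)}$, $j_t$ and $E_t$. All these weight vectors sum to $n$. The function
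\[
 \rho_t(\bm z) := \min_{\bm v \in E_t}\|\bm z-\bm v\|_{\bm w^{(t)}}
\]
is a Euclidean seminorm, and by Lemma~\ref{lem:width},
\begin{equation}\label{eq:rho}
 \rho_t(\bm u)^2 \le \frac{en}{j_t} \le \frac{e}{c_1}\cdot\frac nk\cdot\eta_t^2 \qquad \forall \bm u \in K.
\end{equation}
Let $\tau$ be the first index with $s_\tau \le k$. As $s_{t+1} \le \frac34 s_t$, we have $\sum_{t<\tau}\eta_t \le \sum_{l \ge 0}(\frac34)^{l/4} \le 15$.

\medskip\noindent
{\bf Claim I.} \emph{For $t<\tau$ and $\bm z \in \setR^n$ one has $\|\bm z\|_{\bm w^{(t)}} \le (1+\frac{\eta_t}{2})\|\bm z\|_{\bm w^{(t+1)}} + 4\rho_t(\bm z)$.}\\
{\bf Proof of Claim I.} Write $\bm z = \bm v+\bm r$ with $\bm v \in E_t$ and $\|\bm r\|_{\bm w^{(t)}} = \rho_t(\bm z)$. Since $\bm w^{(t+1)} \le 2\bm w^{(t)}$, we have $\|\bm r\|_{\bm w^{(t+1)}} \le \sqrt2\rho_t(\bm z)$. Lemma~\ref{lem:round} and the bound $(1-\delta)^{-1/2} \le 1+\delta$ for $0 \le \delta \le \frac12$ give
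\[
 \|\bm z\|_{\bm w^{(t)}} \le \Big(1+\frac{\eta_t}2\Big)\|\bm v\|_{\bm w^{(t+1)}} + \rho_t(\bm z)
 \le \Big(1+\frac{\eta_t}2\Big)\big(\|\bm z\|_{\bm w^{(t+1)}} + \sqrt2\rho_t(\bm z)\big) + \rho_t(\bm z),
\]
and $\frac32\sqrt2+1 \le 4$. \hfill$\diamond$

\medskip
Now define the Euclidean seminorm $\rho(\bm z) := (\sum_{t<\tau}\rho_t(\bm z)^2/\eta_t)^{1/2}$. Iterating Claim~I and applying Cauchy--Schwarz, we obtain
\[
 \|\bm z\|_2 \le e^{8}\Big(\|\bm z\|_{\bm w^{(\tau)}} + 4\sum_{t<\tau}\rho_t(\bm z)\Big) \le e^8\big(\|\bm z\|_{\bm w^{(\tau)}} + 4\sqrt{15}\cdot\rho(\bm z)\big).
\]
By \eqref{eq:rho} we have $\rho(\bm u)^2 \le \frac{15e}{c_1}\cdot\frac nk$ for all $\bm u \in K$. So the theorem holds with $\bm w := \bm w^{(\tau)}$ and $q := (\frac{15e}{c_1}\cdot \frac nk)^{-1/2}\rho$.
\end{proof}

The factorization is now carried by the coordinates whose weight has dropped to zero.

\begin{proof}[Proof of Theorem~\ref{thm:DR}]
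Put $K$ in maximal determinant position and apply Theorem~\ref{thm:sparsify} with $k := \eps n$. The set $I := \{i \in [n] : w_i=0\}$ has size $m \ge (1-\eps)n$, and
\[
 \|\bm z\|_2 \le \frac{C}{\sqrt\eps}\cdot q(\bm z) \qquad \forall \bm z \in \setR^I .
\]
In particular $q$ is a norm on $\setR^I$. Hence there is a $q$-orthogonal projection $\bm P$ from $\setR^n$ onto $\setR^I$, and it satisfies $q(\bm P\bm u) \le q(\bm u) \le \|\bm u\|_K$. This map and the vectors $\bm e_i \in K$ with $i \in I$ have the claimed properties.
\end{proof}

\section{Cross-polytopes via factorization}\label{sec:complete}

Theorem~\ref{thm:DR} provides all but $k \le \eps n$ of the generators of a cross-polytope. Taking the remaining ones from an inscribed ellipsoid would add $\sqrt{nk}$ to the distance. In this section we show that $O(k)$ suffices.

\begin{theorem}\label{thm:complete}
Let $K \subseteq \setR^n$ be a symmetric convex body and $m \in [n]$. Suppose that $\bm x_1,\ldots,\bm x_m \in K$ and the linear map $\bm P:\setR^n\to\setR^m$ satisfy $\bm P\bm x_i = \bm e_i$ and $\|\bm P\bm u\|_2 \le \kappa\|\bm u\|_K$ for all $\bm u \in \setR^n$. Then
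\[
 d(K,B_1^n) \le 2\kappa\sqrt n + \sqrt2\,(n-m).
\]
\end{theorem}

The idea is to choose the complement of $\mathrm{span}\{\bm x_1,\ldots,\bm x_m\}$ and a Euclidean norm at the same time. We do so with a constrained version of the variational argument of John~\cite{John48}.

\begin{lemma}\label{lem:john}
Let $K \subseteq \setR^n$ be a symmetric convex body and let $H$ be a subspace of codimension $k$, where $1 \le k<n$. Let $q \le \|\cdot\|_K$ be a Euclidean seminorm that is a norm on $H$. Then there is a Euclidean norm $p \le \|\cdot\|_K$ so that $p \ge q/2$ on $H$ and $\|\cdot\|_K \le \sqrt{2k}\cdot p$ on the $p$-orthogonal complement $F$ of $H$.
\end{lemma}
\begin{proof}
Consider the pairs $(A,t)$, where $A$ is a positive semidefinite quadratic form and $t \ge \frac18$, that satisfy
\[
 A \le \|\cdot\|_K^2 \ \text{ on } \setR^n \qquad\text{and}\qquad A \ge t q^2\ \text{ on } H.
\]
They form a compact set. In a fixed basis of $\setR^n$ that extends a basis of $H$, define $\Delta(A) := \det(A)/\det(A|_H)$. This is the determinant of the Schur complement, which is the form $\bm x \mapsto \min_{\bm v \in H}A(\bm x+\bm v)$ on the $k$-dimensional space $\setR^n/H$. Hence $\Delta$ is monotone and homogeneous of degree $k$.

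The function $t^k\Delta(A)$ is continuous on our set of pairs. It is positive at $(\frac12q^2+\delta\|\cdot\|_2^2,\frac12)$, and this pair is feasible for small $\delta>0$. Let $(A,t)$ be a maximizer. Then $A$ is positive definite, and we set $p := \sqrt A$. The pair $(\frac12(A+q^2),\frac12)$ is feasible and has value at least $4^{-k}\Delta(A)$. Therefore $t \ge \frac14$, which gives $p \ge q/2$ on $H$.

A change of basis only multiplies $\Delta$ by a constant, so we may assume that $p$ is the standard Euclidean norm. Let $\bm y \in K^\circ$ and write $\bm y = \bm y_H+\bm y_F$ with $\bm y_H \in H$ and $\bm y_F \in F$. For small $\theta \ge 0$ the pair
\[
 \big((1-\theta)A+\theta\inn{\bm y}{\cdot}^2,\ (1-\theta)t\big)
\]
is feasible. At $\theta=0$, the logarithm of its value has derivative
\[
 -k + \big(\|\bm y\|_2^2-n\big) - \big(\|\bm y_H\|_2^2-(n-k)\big) = \|\bm y_F\|_2^2-2k,
\]
which cannot be positive. Hence every $\bm z \in F$ satisfies $\|\bm z\|_K = \max_{\bm y \in K^\circ}\inn{\bm y_F}{\bm z} \le \sqrt{2k}\cdot p(\bm z)$.
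\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
If $m=n$, then $B_1^n \subseteq \bm PK \subseteq \kappa\sqrt nB_1^n$. Otherwise let $k := n-m$ and apply Lemma~\ref{lem:john} with $H := \mathrm{span}\{\bm x_1,\ldots,\bm x_m\}$ and $q(\bm u) := \|\bm P\bm u\|_2/\kappa$. Let $\bm z_1,\ldots,\bm z_k$ be a $p$-orthonormal basis of $F$. Then the cross-polytope
\[
 L := \conv\Big\{\pm\bm x_1,\ldots,\pm\bm x_m,\pm\frac{\bm z_1}{\sqrt{2k}},\ldots,\pm\frac{\bm z_k}{\sqrt{2k}}\Big\}
\]
is contained in $K$. Conversely, write $\bm u \in K$ as $\bm u = \bm v+\sum_l b_l\bm z_l$ with $\bm v = \sum_i a_i\bm x_i$. Then $p(\bm v)^2+\|\bm b\|_2^2 = p(\bm u)^2 \le 1$, and $\|\bm a\|_2 = \kappa q(\bm v) \le 2\kappa p(\bm v) \le 2\kappa$. Therefore
\[
 \|\bm u\|_L = \|\bm a\|_1+\sqrt{2k}\,\|\bm b\|_1 \le 2\kappa\sqrt n+\sqrt2\,k. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
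For $n \ge 2$, apply Theorem~\ref{thm:DR} with $\eps := n^{-1/3}$. Then Theorem~\ref{thm:complete} applies with $\kappa = Cn^{1/6}$ and $n-m \le n^{2/3}$.
\end{proof}

\section{From maximal determinants to a lower bound}\label{sec:lower}

We now turn to Theorem~\ref{thm:lower}. We call the points $\pm\bm g_1,\ldots,\pm\bm g_N$ the \emph{generators} of $K$. An \emph{average of length $s$} is a vector $\frac1s(\bm v_1+\cdots+\bm v_s)$, where $\bm v_1,\ldots,\bm v_s$ are generators, not necessarily distinct. A generator is an average of length one. The randomness enters only through the following estimates, which we prove in Appendix~\ref{app:random}.

\begin{lemma}\label{lem:random}
With probability $1-o(1)$ both of the following hold.
\begin{enumerate}
\item[(i)] For all $\bm f \in \setR^n$ one has $\frac1N\sum_{l=1}^N|\inn{\bm f}{\bm g_l}| \ge \frac12\|\bm f\|_2$.
\item[(ii)] For all $u \in [n]$, all averages $\bm z_1,\ldots,\bm z_{n-u}$ and all generators $\bm y_1,\ldots,\bm y_u$ such that the lengths of these $n$ vectors add up to at most $u^2/\log n$, one has
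\[
 \vol(\bm z_1,\ldots,\bm z_{n-u},\bm y_1,\ldots,\bm y_u)^2 \le (20u)^u\cdot\vol(\bm z_1,\ldots,\bm z_{n-u})^2 .
\]
\end{enumerate}
\end{lemma}

Given a basis in $K$, part (i) reduces the problem to showing that its dual basis is long. If the basis consists of short averages, this follows from part (ii). As in~\cite{Sza90,Tik19}, the difficulty lies in basis vectors that are spread over many generators. We replace them by short averages using Maurey's empirical method~\cite{Pis81}. This changes volumes by amounts that are governed by minors, and we control all these minors at once by comparing them with an extremal one.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n$ be large and fix an outcome for which Lemma~\ref{lem:random} holds. Let $\bm x_1,\ldots,\bm x_n \in K$ be a basis with $K \subseteq \lambda\,\conv\{\pm\bm x_1,\ldots,\pm\bm x_n\}$. Let $\bm f_1,\ldots,\bm f_n$ be the dual basis and set $\omega_i := \|\bm f_i\|_2$. Every generator satisfies $\sum_i|\inn{\bm f_i}{\bm g_l}| \le \lambda$. Averaging over $l$ and using Lemma~\ref{lem:random}(i), we get
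\[
 \sum_{i=1}^n\omega_i \le D := \max\{2\lambda,\sqrt n\}.
\]
It suffices to show that $D \ge \Omega(n^{2/3}(\log n)^{-1/6})$, since then $D=2\lambda$ for large $n$.

Write $V := \vol(\bm x_{[n]})$. For $T \subseteq [n]$, we measure how much the volume can grow when the vectors in $T$ are exchanged:
\[
 \Phi(T) := \max_{\bm y_1,\ldots,\bm y_{|T|} \in K}\frac{\vol(\bm x_{T^c},\bm y_1,\ldots,\bm y_{|T|})^2}{V^2}
 = \max_{\bm y_1,\ldots,\bm y_{|T|} \in K}\det\big(\inn{\bm f_i}{\bm y_l}\big)_{i \in T,\,l \le |T|}^2 .
\]
By convexity the maximum is attained at generators. Since $\bm x_i \in K$ for all $i$, the function $\Phi$ is monotone under inclusion, and $\Phi(\emptyset)=1$. We abbreviate $\omega^{2T} := (\omega^T)^2$ and define
\[
 M := \max_{T \subseteq [n]}\frac{\Phi(T)}{\omega^{2T}(200|T|)^{|T|}} \ge 1 .
\]

\noindent
{\bf Claim I.} \emph{For $U \subseteq [n]$, $0 \le j \le |U|$ and $\bm y_1,\ldots,\bm y_j \in K$ one has}
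\[
 \vol(\bm x_{U^c},\bm y_1,\ldots,\bm y_j)^2 \le 4^{|U|}(200j)^j\,\omega^{2U}MV^2 .
\]
{\bf Proof of Claim I.} Expand $\bm y_l = \sum_i\inn{\bm f_i}{\bm y_l}\bm x_i$ in the wedge product. Only the indices in $U$ contribute. By the triangle inequality and Lemma~\ref{lem:jacobi},
\begin{align*}
 \vol(\bm x_{U^c},\bm y_1,\ldots,\bm y_j)
 &\le \sum_{T \subseteq U,\,|T|=j}\big|\det(\inn{\bm f_i}{\bm y_l})_{i \in T,\,l \le j}\big|\cdot\vol(\bm x_{U^c\cup T})\\
 &\le \sum_{T \subseteq U,\,|T|=j}\Phi(T)^{1/2}\,\omega^{U\setminus T}\,V .
\end{align*}
There are at most $2^{|U|}$ terms, and each is at most $M^{1/2}(200j)^{j/2}\omega^UV$. \hfill$\diamond$

\medskip
The next claim says that for large sets, the constant $200$ in the definition of $M$ improves. Set $k := \lceil 67D\sqrt{\log n}\,\rceil$.

\medskip\noindent
{\bf Claim II.} \emph{For every $U \subseteq [n]$ of size $u \ge k$ one has $\Phi(U) \le 2(80u)^u\omega^{2U}M$.}\\
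{\bf Proof of Claim II.} Let $\bm y = (\bm y_1,\ldots,\bm y_u)$ be generators that attain $\Phi(U)$. Set $\sigma := 1600eD$ and $s_i := \lceil\sigma\omega_i\rceil$. Each $\bm x_i \in K$ is the expectation of a random generator $\bm v_i$. For $i \in U^c$, let $\bm z_i$ be the average of $s_i$ independent copies of $\bm v_i$, where all choices for different $i$ are independent. In every outcome, the lengths of the $n$ vectors $\bm z_{U^c},\bm y$ add up to at most
\[
 \sigma D+n \le (1600e+1)D^2 \le 67^2D^2 \le \frac{u^2}{\log n}.
\]
So Jensen's inequality in each argument, followed by Lemma~\ref{lem:random}(ii), gives
\begin{equation}\label{eq:jensen}
 \Phi(U)V^2 = \vol(\bm x_{U^c},\bm y)^2 \le \E\big[\vol(\bm z_{U^c},\bm y)^2\big] \le (20u)^u\,\E\big[\vol(\bm z_{U^c})^2\big].
\end{equation}
Any positive semidefinite quadratic form $\phi$ satisfies
\[
 \E[\phi(\bm z_i)] = \Big(1-\frac1{s_i}\Big)\phi(\bm x_i)+\frac1{s_i}\E[\phi(\bm v_i)] \le \phi(\bm x_i)+\frac1{s_i}\E[\phi(\bm v_i)].
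\]
We apply this to one argument of $\vol(\bm z_{U^c})^2$ at a time. Then we use Claim~I for the set $U \cup T$ with $j=|T|$, together with $\omega_i^2/s_i \le \omega_i/\sigma$:
\begin{align*}
 \E\big[\vol(\bm z_{U^c})^2\big]
 &\le \sum_{T \subseteq U^c}\frac{1}{s^T}\,\E\big[\vol(\bm x_{(U\cup T)^c},\bm v_T)^2\big]\\
 &\le 4^u\omega^{2U}MV^2\sum_{T \subseteq U^c}\Big(\frac{800|T|}{\sigma}\Big)^{|T|}\omega^T .
\end{align*}
Since $\sum_{|T|=j}\omega^T \le D^j/j! \le (eD/j)^j$, the last sum is at most $\sum_{j \ge 0}(800eD/\sigma)^j = 2$. Inserting this into \eqref{eq:jensen} proves the claim. \hfill$\diamond$

\medskip
Now let $T$ attain the maximum in the definition of $M$, and let $t := |T|$. If $t \ge k$, then Claim~II gives $200^t \le 2\cdot 80^t$, which is false. So $t<k$.

If $k>n/4$, then $D \ge \Omega(n/\sqrt{\log n})$ and we are done. Otherwise let $S$ consist of the $k$ indices outside $T$ with the smallest values $\omega_i$. Their mean is at most $D/(n-t) \le 2D/n$, so $\omega^S \le (2D/n)^k$. The set $U := T \cup S$ has size $u = t+k \le 2k$. By monotonicity and Claim~II,
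\[
 (200t)^t\omega^{2T}M = \Phi(T) \le \Phi(U) \le 2(80u)^{t+k}\Big(\frac{2D}{n}\Big)^{2k}\omega^{2T}M .
\]
We have $(80u)^t \le e^k(200t)^t$, because $(1+k/t)^t \le e^k$ for $t \ge 1$. It follows that
\[
 1 \le 2\Big(e\cdot160k\cdot\frac{4D^2}{n^2}\Big)^k,
\]
and hence $n^2 \le 1280e\cdot kD^2$. As $k \le 68D\sqrt{\log n}$, we conclude that $D^3 \ge \Omega(n^2/\sqrt{\log n})$.
\end{proof}

It remains to compare the two bounds.

\begin{proof}[Proof of Corollary~\ref{cor:exponents}]
The first statement follows from Theorems~\ref{thm:upper} and~\ref{thm:lower}, because $d(K,B_\infty^n) = d(K^\circ,B_1^n)$. Now suppose that Theorem~\ref{thm:DR} holds with $\eps^{-a}$ in place of $\eps^{-1/2}$. Taking $\eps := n^{-1/(2+2a)}$ and applying Theorem~\ref{thm:complete} yields $R(n) \le O(n^{(1+2a)/(2+2a)})$. For $a<1/2$ this exponent is less than $2/3$, a contradiction.
\end{proof}

\section{Open problems}

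The logarithm in Theorem~\ref{thm:lower} is the entropy of choosing one generator among $N$. We suspect that this loss is real and that it is the upper bound that can be improved.

\begin{question}
Is $R(n) = \Theta(n^{2/3}(\log n)^{-1/6})$?
\end{question}

By Theorem~\ref{thm:complete}, Theorem~\ref{thm:DR} is enough to get $O(n^{2/3})$. For a positive answer it would suffice to keep a factorization constant of $O(\sqrt{n/k})$ while completing the last $k$ generators at a cost of $O(k/\sqrt{\log n})$, for $k \approx n^{2/3}(\log n)^{1/3}$.

The partial colorings of Theorem~\ref{thm:RR} can be computed efficiently, but our proof also uses a basis of exactly maximal determinant and maximizes Euclidean seminorms over $K$.

\begin{question}
Given a polytope $K = \conv\{\pm\bm a_1,\ldots,\pm\bm a_m\} \subseteq \setR^n$, can one find a cross-polytope $L$ with $L \subseteq K \subseteq O(n^{2/3})\cdot L$ in polynomial time?
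\end{question}

\appendix

\section{Proof of Lemma~\ref{lem:random}}\label{app:random}

\begin{proof}[Proof of (i)]
For a unit vector $\bm f$ one has $\E[|\inn{\bm f}{\bm g_l}|] = \sqrt{2/\pi}$. Let $\xi_1,\ldots,\xi_N$ be independent uniform signs. Symmetrization and the contraction principle (see~\cite[Lemma 6.3 and Theorem 4.12]{LT91}) each cost a factor of two and give
\[
 \E\Big[\sup_{\|\bm f\|_2=1}\Big|\frac1N\sum_{l=1}^N|\inn{\bm f}{\bm g_l}|-\sqrt{\frac2\pi}\Big|\Big]
 \le 4\,\E\Big[\Big\|\frac1N\sum_{l=1}^N\xi_l\bm g_l\Big\|_2\Big] \le 4\sqrt{\frac nN} = \frac4{\sqrt n}.
\]
As $\sqrt{2/\pi}>\frac12$, Markov's inequality shows that (i) fails with probability $O(n^{-1/2})$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\bm G$ be the matrix with columns $\bm g_1,\ldots,\bm g_N$. Fix $u$, and fix the indices and signs of all generators that occur in the list. Then $\bm z_i = \bm G\bm a_i$ and $\bm y_l = \bm G\bm b_l$ for deterministic vectors $\bm a_i,\bm b_l \in \setR^N$ with $\|\bm b_l\|_2=1$. If these $n$ coefficient vectors are linearly dependent, the left side of the inequality is zero.

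Otherwise apply the Gram--Schmidt process to $\bm a_1,\ldots,\bm a_{n-u},\bm b_1,\ldots,\bm b_u$ in this order, and let $\bm b_1',\ldots,\bm b_u'$ be the last $u$ orthonormal vectors. The vectors $\bm G\bm b_l'$ are independent standard Gaussians, and they are independent of $\bm z_1,\ldots,\bm z_{n-u}$. Almost surely, the orthogonal complement of $\mathrm{span}\{\bm z_1,\ldots,\bm z_{n-u}\}$ has dimension $u$; let $\bm\Pi$ be the orthogonal projection onto it. Each $\bm b_l$ is a combination of the $\bm a_i$ and of $\bm b_1',\ldots,\bm b_l'$, in which $\bm b_l'$ has a coefficient in $[0,1]$. So Hadamard's inequality and the AM--GM inequality give
\[
 \frac{\vol(\bm z_1,\ldots,\bm z_{n-u},\bm y_1,\ldots,\bm y_u)^2}{\vol(\bm z_1,\ldots,\bm z_{n-u})^2}
 \le \prod_{l=1}^u\|\bm\Pi\bm G\bm b_l'\|_2^2 \le \Big(\frac Zu\Big)^u,
\]
where $Z := \sum_l\|\bm\Pi\bm G\bm b_l'\|_2^2$ is a chi-squared variable with $u^2$ degrees of freedom. Since $\E[e^{Z/4}] = 2^{u^2/2}$, we have $\Pr[Z \ge 20u^2] \le e^{-4u^2}$.

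It remains to count the lists. A list of total length $\ell$ is determined by a sequence of $\ell$ signed indices together with its break points, so there are at most $(4N)^\ell$ of them. For $n \ge 8$, the number of lists of total length at most $u^2/\log n$ is therefore at most $(8N)^{u^2/\log n} \le e^{3u^2}$. Every list has total length at least $n$, so only values of $u$ with $u^2 \ge n$ occur. By the union bound, (ii) fails with probability at most $ne^{-n}$.
\end{proof}

\end{document}
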